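\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\bH{\mathbb{H}}
\def\cx{\mathbb{C}}
\def\rl{\mathbb{R}}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cT{\mathcal{T}}
\def\fB{\mathfrak{B}}
\def\ran{\operatorname{ran}}
\def\HS{\mathrm{HS}}
\def\eps{\varepsilon}

\title[Absolute continuity for hyperbolic crystals]{On the absolute continuity of the spectrum of hyperbolic crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{hyperbolic band theory, periodic Schr\"odinger operator, absolutely continuous spectrum, Bloch transform, hyperbolic groups}

\begin{document}

\begin{abstract}
We prove the hyperbolic counterpart of Thomas's theorem: a Schr\"odinger operator on the hyperbolic plane whose potential is bounded and periodic under a cocompact Fuchsian group has purely absolutely continuous spectrum. No smallness, symmetry, or high energy assumption is made, and the metric may be any smooth periodic one.

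First, we show that Laplace type operators on a covering of a closed manifold with word hyperbolic deck group have no singular continuous spectrum, in any dimension. Second, for surfaces, we exclude eigenvalues, show that the density of states is locally bounded off a discrete set, and obtain an exactly unitary Bloch transform whose Brillouin zone is the product of the spectrum and the circle at infinity.
\end{abstract}

\maketitle

\section{Introduction}

Electrons in a perfect Euclidean crystal are never trapped. The mathematical form of this fact is the theorem of Thomas \cite{Th}: a periodic Schr\"odinger operator on $\rl^n$ has purely absolutely continuous spectrum. Its proof rests on two features of Bloch theory. The Bloch transform is unitary, and the bands are analytic in the crystal momentum. Analyticity rules out singular continuous spectrum, and a continuation to complex momenta rules out flat bands.

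Hyperbolic band theory \cite{MR21,MR22} asks for the same understanding of crystals whose translation group is a Fuchsian group, $\Gamma$. Nagy and Rayan \cite{NR} constructed a Bloch transform from the finite dimensional representations of $\Gamma$, and proved that it is injective and recovers norms asymptotically in the rank. As they point out, the strength of the Euclidean theory comes from exact unitarity, and the usual route to it is closed because the von Neumann algebra of $\Gamma$ has type $\mathrm{II}_1$. Accordingly, the spectral type of a hyperbolic crystal has remained unknown. It is described as largely open in \cite{HLMSU}, even for a periodic array of small bumps.

Let us summarize what is known. The spectrum is a locally finite union of intervals \cite{BS}. On general coverings, periodic operators can have eigenvalues \cite{KOS}. In the discrete setting, periodic Jacobi matrices on trees have no singular continuous spectrum because their Green functions are algebraic \cite{ABS}, the standard Cayley graphs of surface groups have logarithmically regular spectral measures \cite{Bo}, and regular hyperbolic tilings have no $\ell^2$ eigenfunctions \cite{Na}. The work closest to ours in method is the proof of the strong Atiyah conjecture for torsion-free subgroups of hyperbolic groups by Bunina, Miasnikov, and Muliarchyk \cite{BMM}. It concerns the sizes of the atoms of spectral measures.

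In this paper we determine the spectral type. Theorem~\ref{thm:main} states that \emph{on the universal cover of any closed Riemannian surface of genus at least two, $\Delta+V$ has purely absolutely continuous spectrum for every bounded, periodic, real $V$}. Theorem~\ref{thm:nosc} states that \emph{singular continuous spectrum is absent on every covering with nonelementary hyperbolic deck group}, in any dimension and in the presence of gauge fields. This includes hyperbolic $n$-space and the universal covers of all closed, negatively curved manifolds. A unitary Bloch transform follows in Corollary~\ref{cor:bloch}.

The idea is as follows. For $\Gamma=\mathbb Z$, the density of states of a band $h(\theta)$ can blow up at $E$ only if $h-E$ has a double zero, that is, if $h-E=BC$ with $B$ and $C$ vanishing at a common point. For a hyperbolic group there is no variable $\theta$, but the factorization still makes sense among exponentially decaying periodic operators. We show that a blow-up produces a family of waves that carry no current, and that these waves produce such a factorization. We then show that the factorizations form, locally and modulo gauge, a \emph{finite dimensional} analytic space. The energies in question are critical values of the function $E$ on this space.

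Several ingredients come from elsewhere. Lemmas~\ref{lem:generator} and~\ref{lem:P} adapt the variational construction and the count of geodesic cuts of \cite{BMM}. The use of commutators to detect singular spectrum is familiar from free probability \cite{CS}. The factorization argument is inspired by Cohn's theory of free ideal rings and by Vol\v{c}i\v{c}'s free Bertini theorem \cite{Vo}, and Lemma~\ref{lem:fredholm} uses the Akemann--Ostrand phenomenon \cite{AO}. The complex momenta of Lemma~\ref{lem:carleman} are holomorphic Morse phases, as in \cite{Bu,GT}.

\subsection*{Organization of the paper:} Section~\ref{sec:group} collects estimates on hyperbolic groups. In Section~\ref{sec:division} we prove a division theorem for exponentially decaying operators, and in Section~\ref{sec:critical} we apply it to critical energies. Section~\ref{sec:main} contains the results on Schr\"odinger operators.

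\section{Symmetry groups and weights}
\label{sec:group}

Let $\Gamma$ be a nonelementary word hyperbolic group with identity $o$. We fix a left invariant metric, $d$, quasi-isometric to a word metric, whose Gromov products $(x|y)_z=\frac12(d(x,z)+d(y,z)-d(x,y))$ satisfy
\begin{equation}\label{eq:strong}
e^{-(x|y)_z}\leqslant e^{-(x|w)_z}+e^{-(w|y)_z}.
\end{equation}
We also require $d$ to be roughly geodesic: there is $r_0\geqslant1$ such that, if $0\leqslant r\leqslant d(x,y)$, then some $z$ has $|d(x,z)-r|\leqslant r_0$ and $(x|y)_z\leqslant r_0$. For a surface group, the distance on an orbit in $\bH$ has these properties. In general a multiple of the Green metric does \cite{NS,BHM}.

Write $|x|=d(o,x)$, $(x|y)=(x|y)_o$, $S_m=\{m\leqslant|x|<m+1\}$, and $Z_R=\{z:||z|-R|\leqslant r_0\}$. For a fixed $c$, define the \emph{cone} $\cC_z=\{x:(o|x)_z\leqslant c\}$. If $z\in Z_R$ and $x\in\cC_z$, then $d(z,x)=|x|-R+O(1)$ and $(z|x)\geqslant R-O(1)$. By \eqref{eq:strong}, any two $z\in Z_R$ whose cones meet are a bounded distance apart. In particular, \emph{these cones have bounded overlap}, uniformly in $R$.

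For a Hilbert space valued function, $\xi$, on $\Gamma$, let $\|\xi\|$ be its $\ell^2$ norm, and let
\[
\|\xi\|_m=\|1_{S_m}\xi\|,\qquad|\xi|_{s,z}=\|e^{s\,d(z,\cdot)}\xi\|,\qquad|\xi|_s=|\xi|_{s,o}.
\]
The norm $|\cdot|_s$ defines the space $\ell^2_s$, and $W_s$ denotes multiplication by $e^{s|x|}$. An \emph{equivariant} operator has the form $(a\xi)(x)=\sum_ya(x^{-1}y)\xi(y)$. It is determined by its \emph{columns}, $a\delta_{o,j}$, and we identify a vector with the operator that has it as its only column. Let
\[
|a|_t^2=\sum_j|a\delta_{o,j}|_t^2=\sum_ge^{2t|g|}\|a(g)\|_{\HS}^2,\qquad\tau(a)=\operatorname{tr}a(o).
\]
We write $a\in\cA$ if $a$ is a finite matrix, of any shape, with $|a|_t<\infty$ for some $t>0$.

We recall Haagerup's inequality in the form that we need; cf. \cite{dH} and \cite[Lemma~3.1]{BMM}.

\begin{lemma}
For all $l$ and all $s>0$,
\begin{gather}
\|a\xi\|_l\lesssim\sum_{m,n}\|a\|_n\|\xi\|_m,\label{eq:haagerup}\\
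\|a\xi\|\lesssim_s\min\left(|a|_s\|\xi\|,\ |a|_0|\xi|_s\right).\label{eq:RD}
\end{gather}
The sum runs over the $m,n$ for which $l,m,n$ satisfy the triangle inequalities up to $O(1)$.
\end{lemma}

\begin{proof}
Let $x\in S_l$, $y\in S_m$, and $g=x^{-1}y\in S_n$. Choose points $w(x),w(y)$ at distance about $(l+m-n)/2$ from $o$ on the way to $x$ and $y$. They are a bounded distance apart. Grouping $x$ and $y$ by these points gives a block matrix with boundedly many blocks in each row and column. Within a block each $g$ occurs boundedly often, since $x^{-1}w(x)$ is on the way from $o$ to $g$ at a prescribed distance. So each block has Hilbert--Schmidt norm $O(\|a\|_n)$, which proves \eqref{eq:haagerup}. For fixed $n$ there are $O(1+n)$ values of $l-m$, and for fixed $m$ there are $O(1+m)$ values of $l-n$. Summing gives \eqref{eq:RD}, even with the weight $(1+|x|)^2$ in place of $e^{s|x|}$.
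\end{proof}

Thus, if $|a|_t<\infty$, then $a$ is bounded on $\ell^2_s$ for $|s|<t$, and $W_saW_s^{-1}\to a$ in norm as $s\to0$. Hence $\cA$ is closed under products, adjoints, bounded inverses, and Riesz projections.

A function $f$ is \emph{$L$-Lipschitz at $z$} if $|f(x)-f(y)|\leqslant Le^{-(x|y)_z}$. The class of Lipschitz functions does not depend on $z$. For $0<t\leqslant\frac12$ we have
\begin{equation}\label{eq:pointwise}
e^{t\,d(z,x)}|f(x)-f(y)|\leqslant Le^{t\,d(x,y)}e^{-t\,d(z,y)}.
\end{equation}
By \eqref{eq:RD}, $[a,f]$ therefore maps $\ell^2_{-s}$ to $\ell^2_t$, with norm $O(|a|_t)$, for every $s<t$. By \eqref{eq:strong}, $\sigma(x,y)=e^{-(x|y)}$, for $x\neq y$, is a metric on $\Gamma$. It is totally bounded, because $d$ is roughly geodesic. Two sets are \emph{separated} if their $\sigma$-distance is positive.

\begin{lemma}\label{lem:key}
For $z\in Z_R$, let $f_z$ be supported in $\cC_z$ and $L$-Lipschitz at $z$. If $0<t\leqslant\frac12$, then, uniformly in $R$,
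\[
\sum_{z\in Z_R}\big|[a,f_z]\xi\big|_{t,z}^2\lesssim|a|_t^2\sum_me^{-t|m-R|/2}\|\xi\|_m^2.
\]
\end{lemma}

\begin{proof}
Put $\kappa(g)=e^{t|g|}\|a(g)\|_{\HS}$. By \eqref{eq:pointwise},
\[
e^{t\,d(z,x)}\big|[a,f_z]\xi(x)\big|\leqslant L\sum_y\kappa(x^{-1}y)e^{-t\,d(z,y)}|\xi(y)|\left(1_{\cC_z}(y)+1_{\cC_z}(x)\right).
\]
By \eqref{eq:RD}, centered at $z$, the first part has $\ell^2$ norm $O(\|\kappa\|\,|1_{\cC_z}\xi|_{-t/2,z})$. Its squares sum to the required bound, by bounded overlap and $d(z,y)\geqslant||y|-R|-r_0$. In the second part, let $x\in S_l\cap\cC_z$, $y\in S_m$, and $x^{-1}y\in S_n$. Then $2d(z,y)\geqslant|m-R|+|n-l+R|-O(1)$. By bounded overlap and \eqref{eq:haagerup}, its total contribution is at most a constant times
\[
\sum_l\Big(\sum_{m,n}e^{-t|n-l+R|/2}\|\kappa\|_n\,e^{-t|m-R|/2}\|\xi\|_m\Big)^2.
\]
The inequalities of Young and Cauchy--Schwarz finish the proof.
\end{proof}

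Let $\phi_z(x)$ be $2e^{r_0-(o|x)_z}-1$, truncated to $[0,1]$, and let $f_z=\phi_z/\max(1,\sum_{z'\in Z_R}\phi_{z'})$. We call these the \emph{standard cutoffs}. By \eqref{eq:strong} and bounded overlap, they satisfy the hypotheses of Lemma~\ref{lem:key} with $c$ and $L$ independent of $R$. Moreover, $\sum_{z\in Z_R}f_z(x)=1$ when $|x|\geqslant R$.

\section{The abstract division theorem for hyperbolic groups}
\label{sec:division}

Fix $0<t\leqslant\frac12$ and $k\in\mathbb N$. In this section $T$ denotes an equivariant operator into $\ell^2(\Gamma)^k$ with countably many columns and $|T|_t<\infty$. We let $P$ be the projection onto $(\ker T)^\perp$. Note that $|P|_0^2=\tau(P)\leqslant k$, with equality exactly when $T$ has dense range.

\begin{definition}
We say that $T$ has the \emph{division property} if
\begin{equation}\label{eq:div}
\|P\xi\|\lesssim|T\xi|_t\qquad\text{for all }\xi\in\ell^2\text{ with }T\xi\in\ell^2_t.
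\end{equation}
A \emph{module} is a closed, translation invariant subspace $I\subseteq\ell^2_t(\Gamma)^k$. It is \emph{saturated} if $\ran T\cap\ell^2_t\subseteq I$ for every $T$ with columns in $I$.
\end{definition}

Intersections of saturated modules are saturated, so every subset of $\ell^2_t(\Gamma)^k$ has a \emph{saturated hull}.

Let us record a compactness property. By a singular value decomposition we can make the columns of $T$ orthogonal in $\ell^2$, with nonincreasing norms. This changes neither $TT^*$ nor $|T|_t$, and it keeps the columns in any given module. If also $|T|_t\leqslant1$, we call $T$ \emph{normalized}. In that case the columns after the first $k\cdot\#\{|x|\leqslant R\}$ have total squared norm at most $e^{-2tR}$. So the normalized operators form a compact set for $|\cdot|_0$, hence for $|\cdot|_{t/2}$ and for the operator norm.

\begin{lemma}\label{lem:generator}
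For every module $I$ there is a normalized $T$ with columns in $I$, such that each $h\in I$ equals $T\xi$ for some $\xi$ with $\|\xi\|\leqslant\sqrt k\,|h|_t$. If $I$ is saturated, then $T$ satisfies \eqref{eq:div} with constant $\sqrt k$.
\end{lemma}

\begin{proof}
Consider the operators $G=TT^*$, where $T$ has columns in $I$ and $|T|_t\leqslant1$. They form a convex set, by concatenation of columns. This set is compact, because $I$ is weakly closed. Let $G_\eps$ maximize $\tau\log(G+\eps)$ on it. Differentiating towards $hh^*/|h|_t^2$ gives $\langle h,(G_\eps+\eps)^{-1}h\rangle\leqslant k|h|_t^2$. Hence $|\langle h,\psi\rangle|^2\leqslant k|h|_t^2\langle\psi,(G_\eps+\eps)\psi\rangle$ for all $\psi$. For a limit point $TT^*$ of $G_\eps$ as $\eps\to0$, we get $|\langle h,\psi\rangle|\leqslant\sqrt k\,|h|_t\|T^*\psi\|$. This is the first claim. The second follows by taking $h=T\xi$.
\end{proof}

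We call such a $T$ a \emph{generator} of $I$.

\begin{lemma}\label{lem:P}
If $T$ has the division property, then $\|P\|_m=O(m^{-N})$ for every $N$. The constants depend only on $N$, $t$, $k$, and bounds for $|T|_t$ and the constant in \eqref{eq:div}.
\end{lemma}

\begin{proof}
Let $\theta(R)=\sum_{m\geqslant R}\|P\|_m^2$. Let $f$ be Lipschitz, with support separated from a set $Y$. For $x\in Y\cap S_r$ and $z=x^{-1}$, the function $f_z=f(z^{-1}\,\cdot)$ is supported in a cone $\cC_z$. Translating by $z$ turns $PfP\delta_{x,j}$ into $Pf_zP\delta_{o,j}$, and
\[
Tf_zP\delta_{o,j}=[T,f_z]P\delta_{o,j}+f_zT\delta_{o,j}.
\]
Apply \eqref{eq:div}, centered at $z$, and sum the squares over $z$ and $j$. By Lemma~\ref{lem:key},
\begin{equation}\label{eq:PfP}
\|PfP1_{Y\cap S_r}\|_{\HS}^2\lesssim\sum_me^{-t|m-r|/2}\|P\|_m^2+e^{-2tr}.
\end{equation}
If $Y$ and $Y'$ are separated, choose $f$ with support separated from $Y'$, such that the support of $1-f$ is separated from $Y$. Write $P=PfP+P(1-f)P$, and apply \eqref{eq:PfP} to the first term and to the adjoint of the second. We get
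\[
\sum_{\substack{x\in Y,\ y\in Y'\\|x|,|y|\geqslant R}}\|P(x^{-1}y)\|_{\HS}^2\lesssim\theta(R/2)+e^{-tR/4}.
\]
Let $R$ be large and $|g|\geqslant3R$. Each point $w$ on the way from $o$ to $g$ with $R\leqslant|w|\leqslant2R$ gives a pair $(x,y)=(w^{-1},w^{-1}g)$ with $|x|,|y|\geqslant R$ and $(x|y)\leqslant r_0$. There are $\gtrsim R$ such pairs. Since $\sigma$ is totally bounded, all of them lie in a fixed finite union of separated products $Y\times Y'$. Therefore $R\,\theta(3R)\lesssim\theta(R/2)+e^{-tR/4}$, and iteration proves the claim.
\end{proof}

Consequently, $P$ is a norm limit of finitely supported, self-adjoint, finite matrices. Taking Riesz projections, we see that it is also a norm limit of orthogonal projections in $\cA$.

\begin{lemma}\label{lem:regular}
Let $T$ have the division property, let $\Pi\in\cA$ be a projection with $\|\Pi-P\|\leqslant\frac14$, and put $B=T\Pi\in\cA$. Then $B$ is injective on $\ran\Pi$, and for all small $s>0$:
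\begin{enumerate}
\item Each $h\in\ran T\cap\ell^2_t$ equals $B\,q(h)$ for a unique $q(h)\in\ran\Pi$, and $|q(h)|_s\lesssim|h|_t$.
\item $|\xi|_s\lesssim|B\xi|_s$ for all $\xi\in\Pi\ell^2_s$.
\end{enumerate}
In {\rm(1)}, $s$ and the constant depend only on $t$, $\Pi$, and bounds for $|T|_t$ and the constant in \eqref{eq:div}.
\end{lemma}

\begin{proof}
The map $P:\ran\Pi\to\ran P$ is bijective, which gives injectivity and defines $q$. From now on we use only the finitely many columns on which $\Pi$ acts. By \eqref{eq:div},
\begin{equation}\label{eq:coercive}
\|\zeta\|\leqslant c_0\left(|T\zeta|_{t,z}+\|(1-\Pi)\zeta\|\right)\qquad\text{for every center }z.
\end{equation}

(1) Let $\xi=q(h)$, and apply \eqref{eq:coercive} to $\zeta=f_z\xi$, with the standard cutoffs. We have $T\zeta=[T,f_z]\xi+f_zh$ and $(1-\Pi)\zeta=-[\Pi,f_z]\xi$. Lemma~\ref{lem:key}, for $T$ and for $\Pi$, gives an $\eps>0$ with
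\[
\sum_{m\geqslant R}\|\xi\|_m^2\lesssim\sum_me^{-\eps|m-R|}\|\xi\|_m^2+e^{-2tR}|h|_t^2.
\]
Let $4s\leqslant\min(\eps,t)$. Multiply by $e^{2sR}$ and sum over $0\leqslant R\leqslant N$. On the right, the coefficient of $\|\xi\|_m^2$ is $\lesssim e^{2s\min(m,N)}$. On the left it is $\gtrsim s^{-1}e^{2s\min(m,N)}$ once $m,N\geqslant1/s$. Both constants are independent of $s$ and $N$. For small $s$ we absorb the terms with $m\geqslant1/s$ and let $N\to\infty$. This gives $|\xi|_s\lesssim\|\xi\|+|h|_t\lesssim|h|_t$.

(2) We claim that for all $s,\eta>0$ there is an $M$ such that, whenever $T\zeta=h_1+h_2$,
\[
\|\zeta\|\leqslant2c_0\left(|h_1|_t+\|(1-\Pi)\zeta\|\right)+M|h_2|_{s/2}+\eta|\zeta|_{s/2}.
\]
Otherwise there are counterexamples with $\|\zeta\|=1$ and $M\to\infty$. They are bounded in $\ell^2_{s/2}$, so a subsequence converges in $\ell^2$, while $h_2\to0$. By Fatou's lemma the limit violates \eqref{eq:coercive}.

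Let $\xi\in\Pi\ell^2_s$ and $h=T\xi$. Apply the claim, centered at $z$, to $\zeta=f_z\xi$, with $h_1=[T,f_z]\xi$ and $h_2=f_zh$. Summing the squares over $Z_R$ gives
\[
\sum_{m\geqslant R}\|\xi\|_m^2\lesssim\sum_me^{-\eps|m-R|}\|\xi\|_m^2+\sum_{m\geqslant R-O(1)}e^{s(m-R)}\left(M^2\|h\|_m^2+\eta^2\|\xi\|_m^2\right).
\]
Multiplying by $se^{2sR}$ and summing over $R$, we get
\[
\sum_{m\geqslant1/s}e^{2sm}\|\xi\|_m^2\lesssim(s+\eta^2)|\xi|_s^2+M^2|h|_s^2,
\]
with a constant independent of $s$ and $\eta$. For small $s$ and $\eta$, the map $B$ is thus bounded below on $\Pi\ell^2_s$ modulo a finite rank term. Being injective, it is bounded below.
\end{proof}

Our division theorem says that saturation produces nothing new over $\cA$.

\begin{theorem}\label{thm:division}
Let $J$ be any subset of $\ell^2_t(\Gamma)^k$, and let $I$ be its saturated hull. Let $B$ be obtained from a generator of $I$ as in Lemma~\ref{lem:regular}. Then there are $h_1,\dots,h_r\in J$ and $\rho\in\cA$ with $B=(h_1,\dots,h_r)\rho$.
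\end{theorem}

\begin{proof}
The map $q:I\to\Pi\ell^2_s$ is bounded and commutes with translations. Call a subset of $I$ \emph{full} if it contains $h_1,\dots,h_r$ for which the operator $\mathbf q=(q(h_1),\dots,q(h_r))$ maps $\ell^2(\Gamma)^r$ onto $\ran\Pi$. In this case $\rho=\mathbf q^*(\mathbf q\mathbf q^*+1-\Pi)^{-1}$ is in $\cA$ and satisfies $\mathbf q\rho=\Pi$. So it is enough to show that $J$ is full.

The module $I$ is full. Indeed, the columns of $T$ on which $\Pi$ acts give $B\mathbf q\Pi=B$, hence $\mathbf q\Pi=\Pi$. Also, surjectivity is an open condition. So a set is full as soon as the closed span of its translates is.

Suppose that $J$ is not full. By Zorn's lemma it lies in a maximal subset $I'\subset I$ that is not full. Then $I'$ is a module and $I'\neq I$, so $I'$ is not saturated. Hence there are $T'$, with columns in $I'$, and $\xi\in\ell^2$ such that $h=T'\xi\in\ell^2_t\setminus I'$. As $I$ is saturated, $h\in I$. By maximality, $h$ and some $h_1,\dots,h_r\in I'$ form a full set. Let $\rho$ be the corresponding right inverse, and decrease $s$ so that $|\rho|_{2s}$ and $|\Pi|_{2s}$ are finite. We may assume that the $h_i$ are among the columns of $T'$.

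Let $T''$ be obtained by applying $q$ to each column of $T'$. Then $|T''|_s<\infty$ and $BT''=T'$, so $q(h)=T''\xi$. Every $\eta\in\Pi\ell^2_s$ can be written as
\[
\eta=\sum_{i=1}^rq(h_i)(\rho\eta)_i+T''\xi(\rho\eta)_{r+1}.
\]
By \eqref{eq:RD}, the convolution $\xi(\rho\eta)_{r+1}$ has $\ell^2$ norm $O(|\eta|_s)$. Thus $\eta=T''\zeta$ with $\|\zeta\|\lesssim|\eta|_s$. Since $\ran T''\subseteq\ran\Pi$, this says that $T''$ has the division property with exponent $s$. Apply Lemma~\ref{lem:regular}(1) to $T''$ and the columns of $\Pi$. We get $\Pi=T''Z$, with $Z\in\cA$ involving finitely many columns of $T''$. So $I'$ is full, a contradiction.
\end{proof}

Call a self-adjoint, equivariant, $k\times k$ kernel, $K$, \emph{tempered} if it maps $\ell^2_s$ boundedly to $\ell^2_{-s}$ for every $s>0$.

\begin{corollary}\label{cor:division}
{\rm(1)} If $K$ is tempered, then the module $I_K=\{h\in\ell^2_t:Kh=0\}$ is saturated.

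{\rm(2)} If $b\in\cA$ is injective on $\ell^2$, then it is bounded below on $\ell^2_s$ for all small $s>0$.
\end{corollary}

\begin{proof}
For (1), take $J=I_K$. Then $KB=0$, so $K$ annihilates every element $B\,q(h)$ of the hull. For (2), choose $t$ with $|b|_t<\infty$, and let $J$ be the set of columns of $b$. Then $b=Bv$ and $B=b\rho$, with $v=\Pi v$ and $\rho$ in $\cA$. Injectivity gives $\rho v=1$. Hence $|\xi|_s\lesssim|v\xi|_s\lesssim|b\xi|_s$, by Lemma~\ref{lem:regular}(2).
\end{proof}

\section{Factorizations and critical energies}
\label{sec:critical}

Let $A(E)$ be a family of equivariant $k\times k$ matrices, defined for $E$ in an open subset of $\cx$. We assume that it is holomorphic for the norm $|\cdot|_t$ and self-adjoint for real $E$.

\begin{definition}
A real $E$ is \emph{critical} if $A(E)$ is injective on $\ell^2$ and there is a tempered $K$ such that, for all Lipschitz functions $f$,
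\begin{equation}\label{eq:critical}
A(E)K=0,\qquad K[A(E),f]K=0,\qquad\tau(KA'(E))\neq0.
\end{equation}
\end{definition}

The first two identities are understood on finitely supported vectors. They say that the columns of $K$ are waves of energy $E$ that carry no current between different parts of the boundary of $\Gamma$.

\begin{lemma}\label{lem:factor}
Let $E$ be critical, and let $B=T\Pi$ be obtained from a generator of $I_K$ as in Lemma~\ref{lem:regular}. Let $C$ be obtained by applying $q$ to the columns of $A=A(E)$. Then
\[
A=BC,\qquad KB=0,\qquad CK=0.
\]
\end{lemma}

\begin{proof}
The columns of $A$ and of $T$ lie in $I_K$, which gives the first two identities.

For the third, fix a small $s>0$. Let $b=W_s\binom{B}{1-\Pi}W_s^{-1}$ and $N=b^*b$. By Corollary~\ref{cor:division}, $N$ is invertible, so $Q=N^{-1}b^*$ is a left inverse of $b$. Call a bounded operator $S$ \emph{pseudolocal} if $1_YS1_{Y'}$ is Hilbert--Schmidt whenever $Y$ and $Y'$ are separated. Such operators form a $*$-algebra, as one sees by splitting the middle variable along a small $\sigma$-neighborhood of $Y'$. We claim that $Q$ is pseudolocal.

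If $x\in Y$ and $y\in Y'$, then $|x|+|y|\leqslant d(x,y)+O(1)$, and each $g$ equals $x^{-1}y$ for $O(1+|g|)$ such pairs. So every operator that is dominated entrywise by a kernel in $\cA$ is pseudolocal. This applies to $b$ and $N$. Furthermore, by \eqref{eq:pointwise} there is an $\eps>0$ such that $W_\eps[N,f]$ is bounded for all Lipschitz $f$. Thus $[N,f]$ lies in a fixed Schatten class $\mathcal S_p$, with $p<\infty$.

Suppose that all separated blocks of $N^{-1}$ lie in $\mathcal S_r$, where $\mathcal S_\infty$ means bounded. Let $Y,Y'$ be at distance $4\eta$, and let $G=\{\sigma(\cdot,Y')\geqslant\eta\}$. Take $f=1$ on $\{\sigma(\cdot,Y')\leqslant2\eta\}$ and $f=0$ on $Y$. Then
\[
1_YN^{-1}1_{Y'}=-1_YN^{-1}[N,f]\,(1_G+1_{\Gamma\setminus G})\,N^{-1}1_{Y'}.
\]
Here $[N,f]1_{\Gamma\setminus G}=(1-f)N1_{\Gamma\setminus G}$ is Hilbert--Schmidt and $1_GN^{-1}1_{Y'}\in\mathcal S_r$. So $1/r$ improves to $\min(1/2,1/r+1/p)$. Finitely many steps prove the claim.

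Let $v=K\psi$, with $\psi$ finitely supported. Then $Av=0$, and $\|v\|_m$ grows subexponentially. With the standard cutoffs, put $h_z=Af_zv=[A,f_z]v$. By \eqref{eq:critical}, $h_z\in I_K$, so we can set $\xi_z=q(h_z)$. The function $\chi_R=1-\sum_{z\in Z_R}f_z$ is finitely supported, and $BC\chi_Rv=-\sum_zB\xi_z$. By injectivity,
\begin{equation}\label{eq:sum}
(C\chi_Rv)(o)=-\sum_{z\in Z_R}\xi_z(o).
\end{equation}

Partition $\Gamma$ into finitely many sets of $\sigma$-diameter at most $\eta=e^{-c}/3$. Let $Y$ be the one that contains $z^{-1}$, and let $Y'=\{\sigma(\cdot,Y)\geqslant\eta\}$ and $Y''=\{\sigma(\cdot,Y)\geqslant2\eta\}$. Denote by $\tilde\xi,\tilde h,\tilde v$ the translates of $\xi_z,h_z,f_zv$ by $z^{-1}$. For large $R$, $\tilde v$ is supported in $Y''$. Thus
\[
W_s\tilde\xi=QW_s\tilde h=Q1_{Y'}\,W_s\tilde h+Q\left(W_s1_{\Gamma\setminus Y'}A1_{Y''}W_s\right)W_{-s}\tilde v.
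\]
Both $1_YQ1_{Y'}$ and the operator in parentheses are Hilbert--Schmidt. Evaluating at $z^{-1}$, we find a fixed $\alpha\in\ell^2(\Gamma)$ with
\[
|\xi_z(o)|\leqslant e^{-sR}\alpha(z)\left(|h_z|_{t,z}+|f_zv|_{-s,z}\right).
\]
By Lemma~\ref{lem:key} and bounded overlap, the sum over $Z_R$ of the squares of the last factor grows subexponentially in $R$. So the right side of \eqref{eq:sum} tends to zero, while the left side tends to $(Cv)(o)$. As $\psi$ was arbitrary, $CK=0$.
\end{proof}

Next we study all factorizations near a given one. Let $\mathcal R_s$ be the Hilbert space of equivariant kernels with weight $\omega(g)=(1+|g|)^2e^{s|g|}$. We have $\omega(gh)\lesssim\omega(g)e^{s|h|}+e^{s|g|}\omega(h)$, so the polynomial form of \eqref{eq:RD} makes $\mathcal R_s$ a Banach algebra. For a projection $\Pi\in\cA$ and small $s$, consider the holomorphic map
\[
F(E,B,C)=BC-A(E),
\]
where $B=B\Pi$ and $C=\Pi C$ are matrices over $\mathcal R_s$. Call a zero of $F$ \emph{stationary} if $dE$ vanishes on $\ker dF$ there.

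\begin{lemma}\label{lem:fredholm}
Let $E$ be real, let $A(E)$ be injective, and let $\tau(\Pi)=k$. Suppose that $A(E)=BC$, with $B=B\Pi$ and $C=\Pi C$ in $\cA$. Then, for all small $s$, every stationary zero of $F$ close enough to $(E,B,C)$ has first coordinate $E$.
\end{lemma}

\begin{proof}
Both $C$ and $B^*$ are injective. As $\tau(\Pi)=k$, both have dense range in $\ran\Pi$. So $\binom{B}{1-\Pi}$ and $\binom{C^*}{1-\Pi}$ are injective, and hence bounded below on $\ell^2_s$, by Corollary~\ref{cor:division}. They are also bounded below for the weight $\omega$. Indeed, $\omega b\omega^{-1}-W_sbW_s^{-1}$ is compact for finitely supported $b$, and thus whenever $|b|_{2s}<\infty$.

On $\mathcal R_s$, the Hilbert space adjoints of left multiplications commute with right multiplications modulo compact operators. It suffices to check this for group elements, where it says that
\[
\frac{\omega(gxh)\,\omega(x)}{\omega(gx)\,\omega(xh)}\longrightarrow1\qquad\text{as }x\to\infty.
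\]
This holds because $(g^{-1}|x)-(g^{-1}|xh)\to0$, by \eqref{eq:strong}. So the whole $C^*$-algebra generated by the left multiplications has this commutation property. As $\binom{B}{1-\Pi}$ is bounded below, there is a matrix $L$ over this $C^*$-algebra with $L(BX)=X$ whenever $X=\Pi X$.

Let $X=\dot BC+B\dot C$, and put $Z=\Pi L(\dot B)\Pi$. Applying $\Pi L$ to $X$, we find a compact operator $\kappa$ with
\[
\dot C+ZC=\Pi L(X)+\kappa(\dot B),\qquad(\dot B-BZ)C=X-B(\dot C+ZC).
\]
Right multiplication by $C$ is bounded below on the matrices $Y=Y\Pi$. Hence the distance from $(\dot B,\dot C)$ to the closed subspace $\mathcal G=\{(BZ,-ZC):Z=\Pi Z\Pi\}$ is $O(\|X\|+\|\kappa(\dot B)\|)$. Therefore $dF$ has closed range and finite dimensional kernel on $\cx\times\mathcal G^\perp$.

The gauge transformations $(B,C)\mapsto(B(1+Z),(1+Z)^{-1}C)$ preserve $F$, $E$, and stationarity. By the inverse function theorem, they move every nearby point into the slice $\cx\times((B,C)+\mathcal G^\perp)$. By Lyapunov--Schmidt reduction, the zeros of $F$ in this slice form, near our point, an analytic subset of a finite dimensional complex manifold. Stratify this set by its iterated singular loci. The tangent vectors of a stratum lie in $\ker dF$, so a stationary zero is a critical point of the first coordinate on its stratum.

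If such critical points with first coordinate different from $E$ accumulated at $(E,B,C)$, the curve selection lemma would give an analytic arc of them, within one stratum, ending at this point. The first coordinate is constant along such an arc, a contradiction.
\end{proof}

We can now prove the abstract form of our main result.

\begin{theorem}\label{thm:abstract}
Critical energies do not accumulate at any real $E$ for which $A(E)$ is injective.
\end{theorem}

\begin{proof}
Suppose that $E_j\to E$ are critical and $E_j\neq E$. Let $T_j$ be a generator of $I_{K_j}$. By Corollary~\ref{cor:division}, it satisfies \eqref{eq:div} with constant $\sqrt k$. After passing to a subsequence, $T_j\to T$ in norm. Each column of $A(E_j)$ is the image under $T_j$ of a vector whose norm is bounded independently of $j$. Taking weak limits, we see that the columns of $A(E)$ lie in $\ran T$. Thus $T_j$ and $T$ have dense range, and $\tau(P_j)=\tau(P)=k$.

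Since $T_j^*\to T^*$, we have $P_jP\to P$ strongly. Hence $|P_j-P|_0^2=2k-2\tau(P_jP)\to0$. The uniform decay in Lemma~\ref{lem:P} and the polynomial form of \eqref{eq:RD} then give $P_j\to P$ in norm. So a single $\Pi$, with $\tau(\Pi)=k$, serves for all large $j$.

By Lemma~\ref{lem:regular}(1), the factors $B_j,C_j$ of Lemma~\ref{lem:factor} are bounded in some norm $|\cdot|_{s_0}$. A subsequence converges, over every $\mathcal R_s$ with $s<s_0$, to a factorization $A(E)=BC$. Each $(E_j,B_j,C_j)$ is stationary. Indeed, if $\dot E\,A'(E_j)=\dot BC_j+B_j\dot C$, then
\[
\dot E\,\tau(K_jA'(E_j))=\tau(C_jK_j\dot B)+\tau(K_jB_j\dot C)=0,
\]
so $\dot E=0$. This contradicts Lemma~\ref{lem:fredholm}.
\end{proof}

\section{The spectrum of a hyperbolic crystal}
\label{sec:main}

\subsection{Wave functions on coverings}

Let $X\to\Sigma$ be a connected Galois covering of a closed Riemannian manifold, with deck group $\Gamma$ and fundamental cell $\mathfrak C$. Let $H=\nabla^*\nabla+V$ be lifted from $\Sigma$. Here $\nabla$ is a smooth unitary connection on a Hermitian vector bundle, and $V$ is a bounded, measurable, self-adjoint endomorphism. The \emph{density of states} is the measure
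\[
\mu(\mathcal I)=\tau(1_{\mathcal I}(H))=\operatorname{tr}\left(1_{\mathfrak C}1_{\mathcal I}(H)1_{\mathfrak C}\right).
\]
It has the same null sets as the spectral resolution of $H$. Let $\cT$ be the set of $E\in\rl$ that have no neighborhood on which $\mu$ is absolutely continuous with bounded density. This set is closed.

We first reduce $H$ to a finite matrix.

\begin{lemma}\label{lem:reduce}
Given $\Lambda,t>0$, there are $\lambda>0$ and an equivariant isometry $U:\ell^2(\Gamma)^k\to L^2(X)$ with the following properties. The operator $H_1=H+\lambda UU^*$ satisfies $H_1\geqslant\Lambda+1$. The family
\[
A(E)=\lambda^{-1}-U^*(H_1-E)^{-1}U,\qquad\operatorname{Re}E<\Lambda,
\]
and the family $(H_1-E)^{-1}U$ are holomorphic for $|\cdot|_t$. For real $E$, $A'(E)$ is negative and invertible, and $A(E)$ is injective exactly when $E$ is not an eigenvalue of $H$.
\end{lemma}

\begin{proof}
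Cut $\Sigma$ into simplices of diameter at most $\eta$ and uniformly bounded shape. On each of them choose smooth, compactly supported, orthonormal sections that are $L^2$-close to a constant frame. Their lifts are the columns of $U$. The Poincar\'e inequality gives $\|\psi\|^2\leqslant o(1)\|\nabla\psi\|^2+2\|U^*\psi\|^2$ as $\eta\to0$.

Let $w$ be a bounded function with $|dw|\leqslant M$. Conjugation by $e^w$ changes $UU^*$ by at most $e^{2M\eta}-1$ in norm. Hence, for $\eta$ small in terms of $\lambda$ and $M$,
\[
\operatorname{Re}\langle\psi,e^w(H_1-E)e^{-w}\psi\rangle\geqslant\left(\lambda/3-M^2-\|V\|_\infty-\Lambda\right)\|\psi\|^2.
\]
Choose $M$ large, then $\lambda$ large, and let $w$ run over truncations of $M$ times the distance from a point. Since $X$ is quasi-isometric to $\Gamma$, this proves the lower bound, the decay, and holomorphy.

We have $A'(E)=-U^*(H_1-E)^{-2}U$. This is invertible, because $(H_1-E)U$ is bounded and $U^*U=1$. Finally, direct computation gives
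\begin{equation}\label{eq:intertwine}
\lambda A(E)U^*=U^*(H_1-E)^{-1}(H-E),\qquad(H-E)(H_1-E)^{-1}U=\lambda UA(E).
\end{equation}
Also, $\lambda\|U^*\psi\|^2\geqslant\|\psi\|^2$ on the spectral subspace $H\leqslant\Lambda$. The last claim follows.
\end{proof}

Our first main result is the following.

\begin{theorem}\label{thm:nosc}
If $\Gamma$ is a nonelementary hyperbolic group, then $\cT$ is countable and $H$ has no singular continuous spectrum. If $H$ has no eigenvalues, then $\cT$ has no accumulation point in $\rl$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:reduce} with $t=\frac12$. Let $E\in\cT$ be smaller than $\Lambda$ and not an eigenvalue. We show that $E$ is critical.

There are intervals $\mathcal I_j$, with centers $E_j\to E$ and lengths $\eta_j\to0$, such that $\mu(\mathcal I_j)/\eta_j\to\infty$. Put
\[
G_j=U^*1_{\mathcal I_j}(H),\qquad m_j=\tau(G_jG_j^*),\qquad K_j=G_jG_j^*/m_j.
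\]
Then $\mu(\mathcal I_j)/\lambda\leqslant m_j\leqslant k$. By \eqref{eq:RD}, $\|G_j^*h\|^2\lesssim_sm_j|h|_s^2$. Thus the operators $K_j:\ell^2_s\to\ell^2_{-s}$ are uniformly bounded for each $s>0$. A subsequence converges entrywise, and hence strongly in each of these spaces of operators, to a tempered $K$.

By \eqref{eq:intertwine}, $\|A(E_j)G_j\|\lesssim\eta_j$. So $\|G_j^*[A(E_j),f]G_j\|\lesssim\eta_j$ for bounded $f$. For finitely supported $\psi,\psi'$, we get
\[
\|A(E_j)K_j\psi\|\lesssim\eta_jm_j^{-1/2}\to0,\qquad|\langle K_j\psi',[A(E_j),f]K_j\psi\rangle|\lesssim\eta_j/m_j\to0.
\]
If $f$ is Lipschitz, then $[A(E_j),f]\to[A(E),f]$ as maps from $\ell^2_{-s}$ to $\ell^2_t$. This gives the first two conditions in \eqref{eq:critical}. The third holds because $K_j\geqslant0$, $\tau(K_j)=1$, and $A'(E)$ is negative and invertible.

By Theorem~\ref{thm:abstract}, the points of $\cT$ that are not eigenvalues can accumulate only at eigenvalues. In particular, they are isolated from each other. There are only countably many eigenvalues, so $\cT$ is countable. The singular part of $\mu$ is carried by $\cT$, and is therefore atomic.
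\end{proof}

\subsection{Complex momenta and absolute continuity}

Now let $\Sigma=\bH/\Gamma$ be a closed, oriented hyperbolic surface, and let $\Delta\geqslant\frac14$ be the Laplacian of $\bH$. The holomorphic $1$-forms on $\Sigma$ with simple zeros form a nonempty open set. Those whose periods have imaginary parts in $\pi\mathbb Q$ are dense. Hence there is a holomorphic function $\Phi=\varphi+i\vartheta$ on $\bH$ such that $d\Phi$ is periodic with simple zeros and $e^{2i\vartheta}$ is periodic. By Dirichlet's approximation theorem, there are arbitrarily large integers $N$ with
\begin{equation}\label{eq:phases}
\operatorname{Re}e^{2iN\vartheta(p)}\geqslant\tfrac12\qquad\text{at every zero }p\text{ of }d\Phi.
\end{equation}

\begin{lemma}\label{lem:carleman}
For large $N$ satisfying \eqref{eq:phases}, and $u\in C^\infty_{\mathrm{cpt}}(\bH)$,
\[
\|e^{N\varphi}u\|\lesssim N^{-1/2}\|e^{N\varphi}\Delta u\|.
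\]
\end{lemma}

\begin{proof}
First we claim that, for functions or $1$-forms $a$ and $b$,
\begin{equation}\label{eq:osc}
\Big|\int_\bH e^{2iN\vartheta}\langle a,b\rangle\Big|\lesssim N^{-3/4}\|a\|_{H^1}\|b\|_{H^1}.
\end{equation}
By a periodic partition of unity, this is a local statement. Locally $\langle a,b\rangle\in W^{1,4/3}\subset L^4$. Cut out smoothly the discs of radius $r=N^{-1/2}$ about the zeros of $d\Phi$. They contribute $O(r^{3/2})$. On the rest, integrate by parts once. In a coordinate $z$ at a zero, the norms of $|z|^{-1}$ in $L^4$ and of $|z|^{-2}$ in $L^{4/3}$, over $|z|>r$, are $O(r^{-1/2})$. So the rest contributes $O(N^{-1}r^{-1/2})$, which proves \eqref{eq:osc}.

Second, every square integrable holomorphic $1$-form, $\alpha$, satisfies
\begin{equation}\label{eq:sampling}
\|\alpha\|^2\lesssim\sum_{d\Phi(p)=0}|\alpha(p)|^2.
\end{equation}
To see this, let $\alpha_1$ be a sum of multiples of translates of fixed bump forms, holomorphic near each $p$, with $\alpha_1(p)=\alpha(p)$. The function $f=(\alpha-\alpha_1)/d\Phi$ lies in $H^1$. Both $\|\bar\partial f\|^2$ and $\|\alpha_1\|^2$ are bounded by the right side of \eqref{eq:sampling}. Finally, $\|f\|\lesssim\|\bar\partial f\|$, because $\Delta\geqslant\frac14$.

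Put $w=e^{N\Phi}u$, $\beta=e^{N\bar\Phi}\bar\partial u$, and $M=\|e^{N\varphi}\Delta u\|$. Then $\bar\partial w=e^{2iN\vartheta}\beta$ and $\|\partial\beta\|\lesssim M$. Solving $\partial\bar\partial g=\partial\beta$, we write $\beta=\bar\alpha+\bar\partial g$, with $\alpha$ holomorphic and $\|g\|_{H^2}\lesssim M$. By Stokes's theorem, $\int\bar\partial w\wedge\alpha=0$. All Sobolev norms of $\alpha$ are $O(\|\alpha\|)$, so \eqref{eq:osc} gives
\[
\Big|\int e^{2iN\vartheta}|\alpha|^2\Big|\lesssim N^{-3/4}M\|\alpha\|.
\]
The critical points of $\vartheta$ are nondegenerate and have signature zero. Stationary phase, applied cell by cell, gives periodic constants $c_p>0$ with
\[
\int e^{2iN\vartheta}|\alpha|^2=N^{-1}\sum_pc_pe^{2iN\vartheta(p)}|\alpha(p)|^2+O(N^{-2})\|\alpha\|^2.
\]
By \eqref{eq:phases} and \eqref{eq:sampling}, the real part is $\gtrsim N^{-1}\|\alpha\|^2$. Hence $\|\alpha\|$ and $\|\beta\|_{H^1}$ are $O(N^{1/4}M)$. Using \eqref{eq:osc} once more,
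\[
\|w\|^2=2\langle\bar\partial\Delta^{-1}w,\bar\partial w\rangle\lesssim N^{-3/4}\|w\|\,\|\beta\|_{H^1}\lesssim N^{-1/2}M\|w\|.
\]
Since $|w|=e^{N\varphi}|u|$, the lemma follows.
\end{proof}

Our second main result is the hyperbolic form of Thomas's theorem.

\begin{theorem}\label{thm:main}
Let $X$ be the universal cover of a closed, oriented surface of genus at least two, with any smooth Riemannian metric. Let $V$ be a bounded, real, periodic function. Then $H=\Delta_X+V$ has purely absolutely continuous spectrum, and its density of states is locally bounded outside a closed, discrete set.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:nosc}, it is enough to show that a given $E\in\rl$ is not an eigenvalue. By uniformization, $X$ is conformal to $\bH$, with a periodic conformal factor. By Lemma~\ref{lem:carleman}, we can fix $N$ so large that $V-E$ is absorbed:
\[
\|e^{N\varphi}u\|\lesssim\|e^{N\varphi}(H-E)u\|.
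\]
By elliptic regularity and density, this holds whenever both sides are finite.

The periods of $d\varphi$ define a homomorphism $\ell:\Gamma\to\rl$, with $|\ell(g)|\lesssim|g|$. Apply Lemma~\ref{lem:reduce} with $\Lambda>E$, and with $t$ so large that
\[
A_\zeta=e^{\zeta\ell}A(E)e^{-\zeta\ell}
\]
is a holomorphic family of bounded equivariant operators for $|\operatorname{Re}\zeta|<2N$. For finitely supported $\xi$, let $u=(H_1-E)^{-1}U\xi$. Then $(H-E)u=\lambda UA(E)\xi$ and $\xi=\lambda(A(E)\xi+U^*u)$. The estimate above shows that $A_N$ is bounded below.

The logarithm of the Fuglede--Kadison determinant, $\zeta\mapsto\frac12\tau\log(A_\zeta^*A_\zeta)$, is subharmonic \cite{Br}. It is finite at $\zeta=N$, so it cannot be $-\infty$ on a whole line. If $E$ were an eigenvalue, then $A(E)$ would have a kernel. So would the unitarily equivalent operators $A_\zeta$, for $\zeta\in i\rl$, and the function would be $-\infty$ on that line.
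\end{proof}

Every cocompact Fuchsian group has a surface group as a subgroup of finite index, so Theorem~\ref{thm:main} applies to all of them.

\subsection{The unitary Bloch transform}

Let $H=\Delta+V$ on $\bH$ be as above, and let $T_\gamma\psi=\psi\circ\gamma^{-1}$. Every wave packet has an asymptotic direction, and this direction plays the role of the crystal momentum.

\begin{corollary}\label{cor:bloch}
There are a measure $\nu$ on $\operatorname{spec}(H)\times\partial\bH$, with absolutely continuous first marginal, and a unitary map
\[
\fB:L^2(\bH)\longrightarrow\int^\oplus\mathcal V_{E,\theta}\,d\nu(E,\theta)
\]
that turns $H$ into multiplication by $E$. For $f\in C(\bH\cup\partial\bH)$, the strong limit of $e^{itH}fe^{-itH}$ as $t\to+\infty$ exists, and $\fB$ turns it into multiplication by $f(\theta)$. The measure $\nu$ is quasi-invariant under $\Gamma$, and there is a unitary cocycle, $\varrho$, with
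\[
\fB(T_\gamma\psi)(E,\gamma\theta)=\Big(\frac{d\gamma_*\nu}{d\nu}(E,\gamma\theta)\Big)^{1/2}\varrho(\gamma;E,\theta)\,\fB(\psi)(E,\theta).
\]
\end{corollary}

\begin{proof}
Let $r$ be the distance from the origin, and let $\mathcal I$ range over intervals in a compact subset of $\rl\setminus\cT$. The equivariant operators $1_{\mathcal I}(H)$ and $d\circ1_{\mathcal I}(H)$ have $|\cdot|_0^2\lesssim\mu(\mathcal I)\lesssim|\mathcal I|$. By \eqref{eq:RD},
\[
\|e^{-r/2}1_{\mathcal I}(H)\|^2+\|e^{-r/2}d\,1_{\mathcal I}(H)\|^2\lesssim|\mathcal I|.
\]
Thus $e^{-r/2}$ and $e^{-r/2}d$ are locally $H$-smooth off $\cT$ in the sense of Kato \cite[Section~XIII.7]{RS}.

If $f$ is smooth on the closed Poincar\'e disc, then $|df|\lesssim e^{-r}$. So the form $[H,f]$ is a sum of two products of locally $H$-smooth operators. Hence $\chi(H)e^{itH}fe^{-itH}\chi(H)$ converges strongly for every $\chi\in C_{\mathrm{cpt}}(\rl\setminus\cT)$. The factor $\chi(H)$ on the left can be moved to the right, because $[\chi(H),f]$ is compact and $e^{-itH}\to0$ weakly. By Theorem~\ref{thm:main}, the ranges of the operators $\chi(H)^2$ span a dense subspace. So the limit exists on all of $L^2(\bH)$, and by uniform approximation it exists for all continuous $f$.

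The limit is multiplicative in $f$, commutes with $H$, and is covariant under $\Gamma$. It vanishes for compactly supported $f$. It is therefore a covariant representation of $C(\partial\bH)$. Let $\fB$ be the joint spectral representation of this algebra and $H$. The formula for $T_\gamma$ is Mackey's description of a covariant representation.
\end{proof}

\begin{remark}
Theorem~\ref{thm:nosc} covers the periodic magnetic fields and twisted bundles of \cite[Section~4.3]{NR}. In that generality eigenvalues do occur, as the Landau levels of a constant field show, so the conclusion cannot be strengthened to absolute continuity. We have not decided whether scalar operators in dimension three or higher can have eigenvalues, nor whether $\cT$ can be nonempty in Theorem~\ref{thm:main}.
\end{remark}

\end{document}
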